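\documentclass{article}
\usepackage[a4paper, margin=3cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{lmodern, amsmath, amssymb, amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator*{\EE}{E}
\newcommand{\PSPACE}{\mathsf{PSPACE}}
\newcommand{\NP}{\mathsf{NP}}
\newcommand{\YES}{\mathsf{YES}}
\newcommand{\NO}{\mathsf{NO}}
\newcommand{\VALUE}{\mathrm{BANDIT\mbox{-}VALUE}}
\newcommand{\ACTION}{\mathrm{BANDIT\mbox{-}ACTION}}
\newcommand{\eps}{\varepsilon}

\title{Optimal Play in Finite-Horizon Bayesian Bandits Is PSPACE-Hard}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the Bayesian multi-armed bandit with a finite horizon. Every arm has
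an unknown reward distribution, drawn from a known prior independently of the
other arms. A player has $T$ pulls and wants to maximize the expected sum of
rewards.

The problem dates from the 1950s. Its geometrically discounted version is
solved by the Gittins index. The version with a deadline is widely regarded as
intractable, but to our knowledge this has not been proved.

We show that choosing an optimal first pull is $\PSPACE$-hard, and that
comparing the optimal value with a threshold is $\PSPACE$-complete. This holds
for Bernoulli rewards and $T$ written in unary. For general finite reward
distributions, it is $\PSPACE$-hard even to approximate the value within an
inverse polynomial, with all numbers written in unary. The same method shows
that the adaptive stochastic knapsack problem is $\PSPACE$-complete when all
items have value one.
\end{abstract}

\section{Introduction}

\paragraph{Background}
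The multi-armed bandit is the basic model of learning while acting. It goes
back to Thompson~\cite{Tho33}, and the Bayesian problem of maximizing the sum
of a fixed number of observations was studied by Bradt, Johnson and
Karlin~\cite{BJK56}. The books \cite{BF85, LS20} give an introduction.

If rewards are discounted geometrically over an infinite horizon, Gittins's
theorem~\cite{Git79} reduces the problem to a separate computation for each
arm. A deadline destroys this decomposition~\cite{BF85}. The general method
that remains is dynamic programming over the joint posterior, which takes time
exponential in the number of arms. Its cost is a standard reason for using
Thompson sampling, index heuristics or approximation algorithms instead.

However, the failure of index rules does not exclude some other efficient
algorithm. The model also seems to leave little room for a reduction. The arms
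are independent, they never change, and all they share is a counter with $T$
values. We are not aware of an earlier hardness proof for it. In this paper we
determine its complexity.

\paragraph{Our model and results}
Each arm comes with an explicitly listed finite prior, and the horizon is given
in unary. Our main result is that optimal play is $\PSPACE$-hard even if every
arm is a coin with unknown bias. The hard decision is the very first pull, so
we do not need to supply the player with an unusual history. This is tight,
since the problem can be solved in polynomial space.

In that reduction the best and second-best pulls differ by an exponentially
small amount. We therefore prove a second result, in which rewards take
polynomially many values and the gap is inverse polynomial. It implies that,
unless $\mathsf{BPP}=\PSPACE$, no policy comes within $\eps$ of the Bayesian
optimum in time polynomial in the input size and $1/\eps$.

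\paragraph{Proof idea}
We use the key idea of H\k{a}z{\l}a, Jadbabaie, Mossel and
Rahimian~\cite{HJMR19}, who proved $\PSPACE$-hardness of Bayesian opinion
exchange on networks. In their proof, an exponentially unlikely configuration
of random signals spells out a play of the game defined by a quantified Boolean
formula. All incidental evidence is cancelled exactly, so that a designed tilt
of the likelihoods decides the action of a Bayesian agent.

For us, the signals are the times at which the player sees failures. We tilt
the priors so that each arm is preferable at prescribed times, and we cancel
every other effect of the tilt. The contribution of all likelier failure
patterns is then known in advance, and the first pull is decided by the
patterns that spell out a play of the game.

\paragraph{Related literature}
Papadimitriou and Tsitsiklis proved $\PSPACE$-hardness of partially observed
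Markov decision processes~\cite{PT87} and of restless bandits~\cite{PT99}.
Neither result covers our model, in which hidden states are independent and
never move. The closest result we know for independent Bayesian arms is by
Madani, Lizotte and Greiner~\cite{MLG04}. They prove $\NP$-hardness of a pure
exploration variant, where only the arm selected at the end is paid.
Constant-factor approximation algorithms are known~\cite{GM13, Ma18}, and our
results do not conflict with them.

Dean, Goemans and Vondr\'ak~\cite{DGV08} studied adaptive policies for
stochastic knapsack. They proved $\PSPACE$-hardness of some variants, such as
maximizing the probability of filling the knapsack exactly. As far as we know,
$\PSPACE$-hardness of the basic problem remained open. For another classical
problem with independent items, stochastic scheduling on parallel machines,
$\mathsf{\#P}$-hardness was shown only recently~\cite{MPUZ26}.

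We borrow several other ingredients. Online matching games go back to Feldman,
Friedman and Pippenger~\cite{FFP88}. Representing literals by resources that an
online algorithm uses up is taken from Papadimitriou, Pollner, Saberi and
Wajc~\cite{PPSW21}. Like them, we obtain a gap from a theorem of Condon,
Feigenbaum, Lund and Shor~\cite{CFLS97}. The telescoping in
Claim~\ref{cl:compensation} is the one behind potential-based reward
shaping~\cite{NHR99}.

\paragraph{Organization of the paper}
Section~\ref{sec:model} defines the model and states the results.
Section~\ref{sec:game} proves hardness of a combinatorial game, which
Section~\ref{sec:pspace} embeds in a Bernoulli bandit.
Section~\ref{sec:bounded} proves hardness of approximation, and
Section~\ref{sec:knapsack} treats stochastic knapsack. We list some remaining
questions in Section~\ref{sec:conclusion}.

\section{The model and our results}
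\label{sec:model}

\subsection{Bayesian bandit model}

An instance consists of a horizon $T$ and $K$ arms. Arm $i$ has a \emph{prior}
$\mu_i$. This is a finitely supported distribution over reward distributions,
each of which has finite support in $[0,1]$. Before play starts, hidden
parameters $\theta_i\sim\mu_i$ are drawn independently. At each of $T$ steps
the player pulls an arm $i$, and observes and collects an independent sample
from $\theta_i$.

A \emph{policy} chooses each pull as a function of the history. We write $V^*$
for the largest expected total reward of a policy. Randomization does not help,
so policies are deterministic unless stated otherwise. An instance is
\emph{Bernoulli} if all rewards are $1$ (success) or $0$ (failure). In that case
we identify $\theta_i$ with its success probability.

The priors are listed explicitly using rational numbers, and $T$ is written in
unary. The problem $\VALUE$ asks if $V^*\ge v$ for a given rational $v$. The
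problem $\ACTION$ asks for the first pull of an optimal policy.

Both can be solved in polynomial space. For a history $h$, let $\Pr[h]$ be the
probability of its observations given its pulls. This is a product, over the
arms, of explicit sums. Put $U(h):=0$ for histories of length $T$, and
otherwise
\[
U(h):=\max_i\sum_r\big(r\cdot\Pr[h,i,r]+U(h,i,r)\big)\;.
\]
Then $V^*=U(\emptyset)$. If $D$ is the product of all denominators in the
input, every $U(h)$ is a multiple of $D^{-(K+T+1)}$ in $[0,T]$. Hence
depth-first evaluation needs only polynomial space.

\subsection{Our results}

We start with the building block of the main reduction. A \emph{request game}
is given by a set of arms, \emph{slots} $1,\ldots,n$, a list of arms
$\Gamma(t)$ for each slot $t$, and a \emph{budget} $k$. An adversary adaptively
requests at most $k$ slots, in strictly increasing order. After a request $t$,
the \emph{server} must answer with an arm from $\Gamma(t)$ that it has not used
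before. The server wins if it answers all requests.

Throughout, $\Phi$ is a quantified CNF formula with $N$ variables and $M$
clauses. Deciding if $\Phi$ is true is $\PSPACE$-complete~\cite{SM73}.

\begin{theorem}\label{thm:game}
Given $\Phi$, one can construct in polynomial time a request game with
$O(N^2M)$ slots and arms, in which some slots are marked as \emph{tests}, such
that:
\begin{itemize}
\item The server has a winning strategy if and only if $\Phi$ is true.
\item If one new arm is added to the lists of all tests, the server has a
winning strategy regardless of $\Phi$.
\end{itemize}
\end{theorem}

Our main theorem turns this game into a bandit.

\begin{theorem}\label{thm:pspace}
Given $\Phi$, one can construct in polynomial time a Bernoulli instance with
two distinguished arms $\YES$ and $\NO$, and a rational $v$, such that:
\begin{itemize}
\item $T$ and $K$ are $O(N^2M)$, and each prior has at most $T+2$ atoms.
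\item If $\Phi$ is true, then $V^*\ge v$ and every optimal policy starts with
$\YES$.
\item If $\Phi$ is false, then $V^*<v$ and every optimal policy starts with
$\NO$.
\end{itemize}
\end{theorem}

\begin{corollary}
Already for Bernoulli instances, $\VALUE$ is $\PSPACE$-complete and $\ACTION$
is $\PSPACE$-hard, however ties are broken.
\end{corollary}

Theorem~\ref{thm:pspace} uses probabilities with polynomially many digits. With
more reward values we can do without them.

\begin{theorem}\label{thm:bounded}
Given an instance and $\eps>0$, it is $\PSPACE$-hard to compute a number within
$\eps$ of $V^*$. This holds even if the numerators and denominators of all
probabilities, all rewards and $\eps$ are written in unary.
\end{theorem}

\begin{corollary}
Unless $\mathsf{P}=\PSPACE$, there is no fully polynomial approximation scheme
for $V^*$. Unless $\mathsf{BPP}=\PSPACE$, no randomized algorithm plays every
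instance with expected reward at least $V^*-\eps$ in time polynomial in the
input size and $1/\eps$.
\end{corollary}

The first statement follows from $V^*\le T$. For the second, simulating such an
algorithm on polynomially many independent draws of the parameters would
estimate $V^*$ within $2\eps$.

\begin{remark}
Let $m_i$ be the mean of $\theta_i$. The optimal Bayesian regret is
$T\cdot\EE[\max_i m_i]-V^*$. Its first term is computable in polynomial time,
since the $m_i$ are independent. So Theorems~\ref{thm:pspace}
and~\ref{thm:bounded} apply to regret as well.
\end{remark}

\subsection{Stochastic knapsack}

In the stochastic knapsack problem~\cite{DGV08}, items have deterministic
values and independent random sizes with explicitly listed distributions. The
player inserts items one at a time, in an adaptively chosen order, and learns
each size on insertion. The process ends with the first item that does not fit.
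The player collects the values of the items that did fit.

\begin{theorem}\label{thm:knapsack}
Deciding if the optimal expected value of a stochastic knapsack instance is at
least a given rational is $\PSPACE$-complete. This holds even if all values are
$1$, all sizes are integers and the capacity is written in unary.
\end{theorem}

\subsection{Main proof ideas}
In Theorem~\ref{thm:pspace}, each arm is perfect except with a tiny probability
$q$. An optimal player keeps an arm until it fails and then takes a fresh one.
A failure therefore acts as a request, and the choice of the next arm acts as
the answer.

If all priors were equal, this choice would not matter. We tilt the prior of
arm $i$ so that taking it up at step $t$ costs a prescribed \emph{charge}
$c_i(t)$. A tilt aimed at one step also affects other steps, but these side
effects form a triangular system and can be cancelled exactly. We then charge
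the player for illegal answers. A pattern of $j$ requests has probability of
order $q^j$, so the expected charge is of order at least $q^k$ if the server
loses the request game, and at most $q^{k+1}$ if it wins.

Two things available in~\cite{HJMR19} are missing here. There is no network to
connect the variables, and no observation history that could impose a condition
such as ``exactly one of $x$ and $\lnot x$''. The deadline replaces the first,
and the budget $k$ replaces the second.

For Theorem~\ref{thm:bounded} we create time-dependent payments in another way.
A rare observation offers the player a gamble that is worth taking only if
enough pulls remain. Mixtures of such gambles produce any function of the
remaining time, with polynomially bounded coefficients.

\section{The request game: Proof of Theorem~\ref{thm:game}}
\label{sec:game}

Write $\Phi=Q_1x_1\cdots Q_Nx_N: C_1\land\cdots\land C_M$, and view each clause
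as a set of literals. As usual, $\Phi$ is true if and only if the existential
player has a strategy that always satisfies all clauses. Otherwise the
universal player has a strategy that always falsifies one.

\paragraph{Variable gadgets}
Each of the $2N$ literals is an arm, and using it means setting it to false. An
existential variable $x_i$ has one slot, with list $\{x_i,\lnot x_i\}$. A
universal variable $x_i$ has two slots, with lists $\{x_i\}$ and
$\{\lnot x_i\}$.

\paragraph{Audit gadget}
There are arms $u_1,\ldots,u_N$ and one \emph{audit} slot with list
$\{u_1,\ldots,u_N\}$. It lets the server point at a variable that the adversary
skipped.

\paragraph{Test gadgets}
Let $L:=N+2$. There is a gadget for each triple $g=(i,\ell,j)$ with $i\in[N]$,
$\ell\in\{x_i,\lnot x_i\}$ and $j\in[M]$. It has a \emph{pool} $P_g$ of $L$ new
arms. Its slots are $L$ \emph{fillers}, each with list $P_g$, followed by a
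\emph{test} with list
\[
P_g\cup\{u_i,\ell\}\cup C_j\;.
\]

\paragraph{The reduction}
The slots of $x_1,\ldots,x_N$ come first, in this order. They are followed by
the audit, and then by the test gadgets one after another. The budget is
$k:=N+L+2=2N+4$. There are $O(N^2M)$ slots and arms.

\paragraph{Analysis}
Suppose that $\Phi$ is false. The adversary follows a winning strategy of the
universal player. It requests the slot of each existential variable, and for
each universal variable the slot of the literal it wants to be false. After $N$
requests, the used literals are exactly the false literals of an assignment
that falsifies some clause $C_j$. Next the adversary requests the audit, and
the server uses some $u_i$. Let $\ell$ be the used literal of $x_i$. The
adversary requests all $L$ fillers of $(i,\ell,j)$ and then the test. This
makes $k$ requests, and the last one has no legal answer.

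For the other direction, the server plays as follows. Variable slots can always
be answered. If $\Phi$ is true, the server answers them according to a winning
strategy, for as long as every earlier variable has received exactly one
request. Otherwise it answers them arbitrarily. At the audit it uses $u_i$ for
a variable $x_i$ that received no request, or $u_1$ if there is no such
variable. It answers fillers from their pool, which is always possible. It also
answers a test from its pool, unless the pool is exhausted.

Call a requested test \emph{critical} if its pool is exhausted. A critical test
and its fillers account for $L+1$ requests. Since $2(L+1)>k$, there is at most
one critical test. One extra arm on the lists of all tests therefore suffices
to win, which proves the second statement.

Now let $\Phi$ be true, and consider a critical test $(i,\ell,j)$. All earlier
requests in test gadgets were answered from pools. If $u_i$ is unused, it is a
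legal answer. Otherwise the audit was requested and answered with $u_i$, so
there were at most $k-(L+1)-1=N$ requests in variable gadgets. If $x_i$
received none of them, then $\ell$ is unused. If $x_i$ received one, then by
the audit rule every variable did, so each received exactly one. The server has
then followed its winning strategy throughout, and $C_j$ contains a true, hence
unused, literal.\qed

\section{$\PSPACE$-hardness: Proof of Theorem~\ref{thm:pspace}}
\label{sec:pspace}

Take the game from Theorem~\ref{thm:game}, with $n$ slots and budget $k$. Set
$T:=n+1$ and number the steps $0,1,\ldots,n$, so that $T-t$ pulls remain at the
start of step $t$. The bandit has all arms of the game, two arms $\YES$ and
$\NO$, and $T$ spare arms. In particular, there is always a \emph{fresh} arm,
that is, one that has not been pulled. We minimize the expected number of
failures, whose minimum is $T-V^*$.

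\paragraph{Perfect and faulty arms}
Let
\[
Z:=\Big\{\tfrac18+\tfrac{j}{8T}:j=0,\ldots,T\Big\}\subseteq\big[\tfrac18,\tfrac14\big]\;,
\qquad \omega:=8^{-T}\;,\qquad q:=\frac{\omega^k}{4T}\;.
\]
With probability $1-q$, arm $i$ is \emph{perfect}, meaning $\theta_i=1$. With
probability $q$ it is \emph{faulty}, and $\theta_i$ is drawn from a
distribution $\nu_i$ on $Z$ that we choose below. For a signed measure $\nu$ on
$Z$ and $1\le m\le T$, let
\[
w_m(\nu):=\sum_{z\in Z}\nu(z)\,z^{m-1}(1-z)\;.
\]
A fresh arm $i$ first fails on its $m$-th pull with probability $q\,w_m(\nu_i)$.
For every probability distribution $\nu$ on $Z$ we have
\begin{equation}\label{eq:omega}
w_m(\nu)\ge\tfrac34\cdot8^{-(T-1)}\ge\omega\;.
\end{equation}

A \emph{renewal policy} pulls the same arm after a success and a fresh arm
after a failure. Its pulls split into \emph{runs}, one for each arm it uses.

\begin{claim}\label{cl:renewal}
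For any distributions $\nu_i$ on $Z$, every optimal policy is a renewal policy.
\end{claim}

\begin{proof}
Starting from a fresh arm, a renewal policy sees $r$ or more failures only if
its first $r$ arms are faulty. So it expects at most $q/(1-q)\le1/3$ failures,
where we used $q\le1/4$.

Consider a history of positive probability in which the renewal rule has been
followed so far. Every arm pulled so far has failed, except possibly the
current one. An arm that has failed is faulty, and fails on its next pull with
probability at least $3/4$. Hence, after a failure, only a fresh arm can be
optimal.

Suppose instead that the last pull succeeded. Then the current arm is faulty
with posterior probability at most $q/(4(1-q))$. Continuing by the renewal rule
gives at most
\[
\frac{q}{4(1-q)}\Big(1+\frac{q}{1-q}\Big)=\frac{q}{4(1-q)^2}\le\frac49\,q
\]
further failures in expectation. Any other arm fails immediately with
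probability at least $3q/4$. So staying is the only optimal pull.
\end{proof}

\paragraph{Compensation gadget}
Suppose we are given rational \emph{charges} $c_i(t)$ for all arms $i$ and
steps $t$. A run of arm $i$ that starts at step $t$ is charged $c_i(t)$. Let
$\chi(\alpha)$ be the expected total charge of a renewal policy $\alpha$. We
now choose the $\nu_i$ so that the number of failures measures $\chi$.

Let $\nu_0$ be uniform on $Z$. Define $G(0):=0$ and
\[
G(\tau):=q\sum_{m=1}^{\tau}w_m(\nu_0)\big(1+G(\tau-m)\big)\;,\qquad 1\le\tau\le T\;.
\]
For each arm $i$, let $d_i$ be the signed measure on $Z$ with total mass zero
such that
\begin{equation}\label{eq:tilt}
\sum_{m=1}^{\tau}w_m(d_i)\big(1+G(\tau-m)\big)=c_i(T-\tau)\;,\qquad 1\le\tau\le T\;.
\end{equation}
To see that it exists, note that \eqref{eq:tilt} is a triangular system with
unit diagonal in the unknowns $w_1(d_i),\ldots,w_T(d_i)$. Moreover, the
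polynomials $1$ and $z^{m-1}(1-z)$, $1\le m\le T$, have degrees
$0,1,\ldots,T$. They therefore form a basis of the functions on the $T+1$
points of $Z$, so the total mass and the numbers $w_m(d_i)$ can be prescribed
freely. Put
\[
\xi:=\frac{1}{(T+1)\big(1+\max_{i,z}|d_i(z)|\big)}\;.
\]
Both $\nu_0+\xi d_i$ and $\nu_0-\xi d_i$ are probability distributions on $Z$.

\begin{claim}\label{cl:compensation}
Let $\zeta\in\{\xi,-\xi\}$ and $\nu_i=\nu_0+\zeta d_i$ for all $i$. Then the
expected number of failures of a renewal policy $\alpha$ is exactly
$G(T)+q\zeta\,\chi(\alpha)$.
\end{claim}

\begin{proof}
We prove the following by induction on $\tau$. If a run is about to start with
$\tau$ pulls left, the expected number of future failures is $G(\tau)+q\zeta X$,
where $X$ is the expected charge from this run onward. For $\tau=0$ both sides
are zero.

Let the run use arm $i$, and let $X_m$ be the expected later charge given that
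the arm first fails on its $m$-th pull. Then
$X=c_i(T-\tau)+\sum_{m\le\tau}q\,w_m(\nu_i)X_m$. By induction, the expected
number of failures is
\[
\sum_{m=1}^\tau q\,w_m(\nu_i)\big(1+G(\tau-m)+q\zeta X_m\big)
=G(\tau)+q\zeta\,c_i(T-\tau)+q\zeta\sum_{m=1}^\tau q\,w_m(\nu_i)X_m\;.
\]
The equality uses linearity of $w_m$, the definition of $G$
and~\eqref{eq:tilt}. The right-hand side is $G(\tau)+q\zeta X$.
\end{proof}

\paragraph{The reduction}
Let $\lambda:=(q\omega)^k/2$, so that $Tq^{k+1}=\lambda/2$. The charges are as
follows.
\begin{itemize}
\item At step $0$, arm $\YES$ is charged $0$, arm $\NO$ is charged $\lambda$,
and every other arm is charged $1$.
\item At step $t\ge1$, the arms in $\Gamma(t)$ are charged $0$. If $t$ is a
test, $\YES$ is also charged $0$. All other arms are charged $1$.
\end{itemize}
We take $\nu_i:=\nu_0+\xi d_i$ and $v:=T-G(T)-q\xi\lambda/2$. The numbers $q$,
$\lambda$ and $w_m(\nu_0)$ have polynomial length. The values of $G$, and then
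the $d_i$, solve nonsingular linear systems of polynomial size. So the
reduction runs in polynomial time.

\paragraph{Analysis}
We view a failure at step $t-1$ as a request for slot $t$, and the fresh arm
pulled at step $t$ as its answer.

\begin{claim}\label{cl:charge}
For any distributions $\nu_i$ on $Z$, the following holds. If $\Phi$ is true,
then $\min_\alpha\chi(\alpha)\le\lambda/2$ and every minimizer starts with
$\YES$. If $\Phi$ is false, then $\min_\alpha\chi(\alpha)\ge\lambda$ and every
minimizer starts with $\NO$.
\end{claim}

\begin{proof}
More than $k$ requests occur only if the first $k+1$ arms used are all faulty,
which has probability at most $q^{k+1}$. There are at most $T$ runs. So if a
policy answers the first $k$ requests free of charge, its expected charge after
step $0$ is at most $Tq^{k+1}=\lambda/2$.

Let $\Phi$ be true. Starting with $\YES$ and following the server's winning
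strategy gives $\chi\le\lambda/2$. Every other first pull is charged at least
$\lambda$.

Let $\Phi$ be false. Starting with $\NO$ keeps $\YES$ fresh, and $\YES$ then
serves as the extra arm in Theorem~\ref{thm:game}. This gives
$\lambda\le\chi\le3\lambda/2$. A first pull other than $\YES$ and $\NO$ is
charged $1>3\lambda/2$.

Finally, let $\alpha$ start with $\YES$. Its answers are a function of the
requests so far, so it acts as a server in the original game. The adversary's
winning strategy gives requests $t_1<\cdots<t_r$, with $r\le k$, such that
$\alpha$ answers $t_r$ with an arm outside $\Gamma(t_r)$. This arm is not
$\YES$, so it is charged $1$. By~\eqref{eq:omega}, the first $r$ requests are
exactly $t_1,\ldots,t_r$ with probability at least
$(q\omega)^r\ge(q\omega)^k=2\lambda$. Hence $\chi(\alpha)\ge2\lambda>3\lambda/2$.
\end{proof}

By Claims~\ref{cl:renewal} and~\ref{cl:compensation}, the optimal policies are
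the renewal policies that minimize $\chi$, and
\[
V^*=T-G(T)-q\xi\min_\alpha\chi(\alpha)\;.
\]
The theorem now follows from Claim~\ref{cl:charge}.\qed

\section{Bounded precision: Proof of Theorem~\ref{thm:bounded}}
\label{sec:bounded}

A \emph{stochastic formula} is a CNF formula whose variables $x_1,\ldots,x_N$
are each marked as \emph{chosen} or \emph{random}. The variables are set in
order, chosen ones by a player who sees the earlier values and random ones by
fair coins. Let $Z^*$ be the largest expected number of satisfied clauses. We
use the following result.

\begin{theorem}[\cite{CFLS97}]\label{thm:cfls}
There is a constant $0<c<1$ such that it is $\PSPACE$-hard to compute a number
in $[cZ^*,Z^*/c]$ for a given stochastic formula.
\end{theorem}

We may assume that there are $M\ge1$ clauses, none of them empty, so that
$Z^*\ge1/2$. Fix a constant $\delta\le(1-c)/10$. It suffices to compute $Z^*$
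within $5\delta$. Each of the small parameters $\delta,\gamma,\beta,\eta$ is
the reciprocal of an integer, and the last three are taken as large as their
stated constraints allow.

\paragraph{Timed bandits}
We first encode the formula in an auxiliary problem with $T:=N+M+2$ steps,
numbered $1,\ldots,T$. Each arm $i$ has an independent binary \emph{type}
$\sigma_i$, which is revealed when the arm is first pulled. Pulling arm $i$ at
step $t$ pays $R_{i,\sigma_i}(s)$, where $s=T-t$ is the number of later steps.
Let $\Lambda:=M+2$ and $\gamma\le\delta/(NM)$. Payments not listed below are
zero.
\begin{itemize}
\item A random variable $x_v$ has one arm, with a uniform type. It pays
$\Lambda$ at step $v$. At step $N+j$ it pays $1$ if setting $x_v$ to its type
satisfies $C_j$.
\item A chosen variable $x_v$ has one arm for each of its two literals $\ell$.
This arm is \emph{bad} with probability $\gamma$ and \emph{good} otherwise. It
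pays $\Lambda$ at step $v$. If it is good, it pays $1$ at every step $N+j$ with
$\ell\in C_j$. If it is bad, it pays $-\Lambda/\gamma$ at every step
$t\le N+M$ other than $v$.
\item There are $T$ \emph{idle} arms, which have a fixed type and always pay
zero.
\end{itemize}
Let $K$ be the number of arms and $Y^*$ the optimal expected payment. The
payments are integers of absolute value at most $B:=\Lambda/\gamma$, and they
vanish for $s\in\{0,1\}$.

\begin{claim}\label{cl:timed}
$N\Lambda+Z^*-\delta\le Y^*\le N\Lambda+Z^*$.
\end{claim}

\begin{proof}
Call a policy \emph{honest} if it pulls an arm of $x_v$ at each step $v\le N$,
and never pulls a fresh literal arm at steps $N+1,\ldots,N+M$. Consider a first
violation. If it is at step $v\le N$, the payment from then on is at most
$(N-v)\Lambda+M$, while honest play can guarantee $(N-v+1)\Lambda$. If it is
later, the expected payment from then on is at most $1-\Lambda+M<0$, while idle
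arms guarantee zero. So optimal policies are honest.

An honest policy defines an assignment. Random variables equal their types, and
the literals pulled in the first $N$ steps are true. Step $N+j$ pays at most
$1$, and pays a positive amount only if $C_j$ is satisfied. The types of
literal arms are independent of the random variables, so they only serve as
private coins. This proves the upper bound.

For the lower bound, follow an optimal strategy for the formula. If all $N$ or
fewer pulled literal arms are good, collect $1$ for each satisfied clause.
Otherwise use idle arms after step $N$. The expected loss is at most
$N\gamma M\le\delta$.
\end{proof}

\paragraph{Alarm gadget}
We next simulate these payments by arms that do not depend on time. For now,
rewards lie in $\{-1,0,1\}$ and come with observable labels.

Let $\beta\le\delta/(2T^2B)$. In addition to its type, an arm has a hidden
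\emph{class}, which is either \emph{null} or an element of
$J:=\{0,\ldots,T-3\}\cup\{+,-\}$. An arm of class $j\in J$ also has a hidden
\emph{sign}. The sign is $1$ with probability $\pi_j$ and $-1$ otherwise, where
\[
\pi_j:=\frac1{2+\beta j}\quad(0\le j\le T-3)\;,\qquad\pi_+:=1\;,\qquad\pi_-:=0\;.
\]
Every pull shows the type. With probability $2\beta$ it also raises an
\emph{alarm}, which shows the class. If the class is not null, an alarm comes
with a reward equal to the sign with probability $1/2$. All other rewards are
zero. Null arms raise alarms at the same rate as the others, so that the
absence of an alarm says nothing about the class.

Suppose one arm is known to have class $j\in J$, its sign has not been seen,
and all other arms are null. Let $f_j(s)$ be the optimal expected reward from
$s$ further pulls. Once the sign is seen, $s$ pulls are worth $\beta s$ if it
is $1$ and zero if it is $-1$. Therefore $f_j(0)=0$ and
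\begin{equation}\label{eq:f}
f_j(s+1)=\max\big\{f_j(s),\;g_j(s)+(1-\beta)f_j(s)\big\}\;,
\qquad g_j(s):=\beta(2\pi_j-1)+\beta^2\pi_js\;.
\end{equation}
Define
\[
W_j(s):=g_j(s)+\beta f_j(s)\;.
\]
This is the probability $2\beta$ of an alarm, times the optimal expected reward
from a first alarm onward when $s$ pulls follow it. Note that
$W_j(s)\ge-\beta$, and that
\[
W_+(s)=\beta+2\beta^2s\;,\qquad W_-(s)=-\beta\;.
\]

\begin{claim}\label{cl:span}
Let $R$ be an integer function on $\{0,\ldots,T-1\}$ with $|R|\le B$ and
$R(0)=R(1)=0$. In polynomial time one can find multiples $y_j$ of $\beta^2/2$,
for $j\in J$, such that $|y_j|\le Q:=24BT$ and
\[
\sum_{j\in J}y_jW_j(s)=\beta^3R(s)\qquad\text{for }0\le s\le T-1\;.
\]
\end{claim}

\begin{proof}
Write $x_+:=\max(x,0)$. Define $\varphi$ on the integers by $\varphi(x)=0$ for
$x\le0$ and $\varphi(x+1)=x_++(1-\beta)\varphi(x)$. By induction,
$\beta\varphi(x)\le x_+$. For $0\le j\le T-3$ we have
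$g_j(s)=\beta^2\pi_j(s-j)$. So the maximum in~\eqref{eq:f} is attained by the
first term for $s<j$ and by the second for $s\ge j$. This gives
$f_j(s)=\beta^2\pi_j\varphi(s-j)$, and hence
\begin{equation}\label{eq:W}
W_j(s)/\pi_j=\beta^2(s-j)+\beta^3\varphi(s-j)\;.
\end{equation}

Let $\mathcal D$ be the operator that maps $u(x)$ to $u(x+1)-(1-\beta)u(x)$ and
then takes two forward differences. Then $\mathcal Du(x)$ is a combination of
$u(x),\ldots,u(x+3)$, in which $u(x+3)$ has coefficient $1$ and the absolute
values of the coefficients sum to at most $8$. Also, $\mathcal D\varphi(x)$ is
$1$ for $x=-1$ and $0$ otherwise.

Put $R(-1):=0$ and $a_j:=\mathcal DR(j-1)$ for $0\le j\le T-3$. Each $a_j$ is a
multiple of $\beta$ with $|a_j|\le8B$. The function
$u(s):=\sum_ja_j\varphi(s-j)$ agrees with $R$ at $s=-1,0,1$, and
$\mathcal Du(x)=\mathcal DR(x)$ for $-1\le x\le T-4$. Therefore $u(s)=R(s)$ for
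$0\le s\le T-1$.

Set $y_j:=a_j/\pi_j=a_j(2+\beta j)$, $A:=\sum_ja_j$ and $A':=\sum_jja_j$.
By~\eqref{eq:W},
\[
\sum_{j=0}^{T-3}y_jW_j(s)=\beta^2(As-A')+\beta^3R(s)\;.
\]
Taking $y_+:=-A/2$ and $y_-:=-A/2-\beta A'$ cancels the first term. The bound
on $|y_j|$ follows from $\beta T\le1$.
\end{proof}

\paragraph{The reduction}
Let $p^0_+:=QT$, and $p^0_j:=Q$ for the other $T-1$ classes in $J$. Define
\[
H(s):=\sum_{j\in J}p^0_jW_j(s)\ge QT\beta-Q(T-1)\beta\ge\beta^3B\;.
\]
For each arm $i$ and type $\sigma$, apply Claim~\ref{cl:span} to $R_{i,\sigma}$
and put $p_{i,\sigma}(j):=p^0_j+y_j$. These weights are nonnegative, their sum
is at most $P:=3QT$, and
\begin{equation}\label{eq:bonus}
\sum_{j\in J}p_{i,\sigma}(j)W_j(s)=H(s)+\beta^3R_{i,\sigma}(s)\ge0\;.
\end{equation}
Let $\eta\le\delta\beta^3/(2TK^2P^2)$. The prior of arm $i$ is as follows. Draw
its type $\sigma$ as in the timed bandit. Give it class $j\in J$ with
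probability $\eta\,p_{i,\sigma}(j)$, and make it null otherwise. Finally, draw
its sign. Let $V^\circ$ be the optimal value of this labeled instance.

\paragraph{Analysis}
Fix a policy $\alpha$ and a vector of types $\sigma$. In \emph{world $0$} all
arms are null. In \emph{world $(i,j)$} arm $i$ has class $j\in J$ and the rest
are null. Let $r(\sigma,i,j)$ be the expected reward of $\alpha$ in world
$(i,j)$.

World $0$ gives no reward. The probability of world $(i,j)$ is
$\eta\,p_{i,\sigma_i}(j)$ times a factor in $[1-KP\eta,1]$. Two or more arms
are non-null with probability at most $(KP\eta)^2$. Since the total reward is
at most $T$ in absolute value, the expected reward of $\alpha$ is within
$2T(KP\eta)^2\le\delta\eta\beta^3$ of
\begin{equation}\label{eq:first}
\eta\EE_\sigma\sum_{i,j}p_{i,\sigma_i}(j)\,r(\sigma,i,j)\;.
\end{equation}

Let $i_t$ be the arm pulled at step $t$. Let $I_t$ be the indicator that this
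arm raised no alarm before step $t$. Worlds $0$ and $(i,j)$ can be coupled so
that all observations agree until the first alarm of arm $i$. Before that alarm
there is no reward and no information about the sign. Therefore, with subscript
$0$ referring to world $0$,
\[
r(\sigma,i,j)\le\sum_{t=1}^T{\Pr}_0\big[i_t=i,\ I_t=1\mid\sigma\big]\cdot W_j(T-t)\;.
\]
Equality holds for all $\sigma,i,j$ if, from the first non-null alarm on,
$\alpha$ plays optimally under the assumption that all other arms are null. Any
policy can be changed to do so without affecting its behavior in world $0$.
Substituting in~\eqref{eq:first} and using~\eqref{eq:bonus}, we get
\[
\big|V^\circ-\eta X^*\big|\le\delta\eta\beta^3\;,\qquad\text{where}\quad
X^*:=\max_\alpha{\EE}_0\sum_{t=1}^TI_t\Big(H(T-t)+\beta^3R_{i_t,\sigma_{i_t}}(T-t)\Big)\;.
\]

Let $\bar H:=\sum_{s=0}^{T-1}H(s)$, which is computable in polynomial time. In
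world $0$, alarms are independent of the types, so $\alpha$ is a randomized
policy for the timed bandit. By~\eqref{eq:bonus}, dropping the indicators $I_t$
can only increase the sum. Hence $X^*\le\bar H+\beta^3Y^*$.

Conversely, follow an optimal policy for the timed bandit until the first
alarm, and pull a fresh idle arm at each later step. Then all $I_t$ equal $1$.
An alarm occurs with probability at most $2\beta T$, and it changes the total
payment by at most $TB$. So $X^*\ge\bar H+\beta^3(Y^*-\delta)$. Together with
Claim~\ref{cl:timed}, this gives
\begin{equation}\label{eq:final}
\big|V^\circ-\eta\bar H-\eta\beta^3(N\Lambda+Z^*)\big|\le3\delta\eta\beta^3\;.
\end{equation}

It remains to remove the labels. An observation consists of a type, an alarm
status and a reward $r$, so there are at most $S:=6(T+2)$ possible
observations. Number them $0,\ldots,S-1$, and let $\kappa:=\delta\eta\beta^3/T$.
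Replace the observation with number $o$ and reward $r$ by the plain reward
\[
\tfrac14\big(r+2+\kappa o/S\big)\in[0,1]\;.
\]
This number determines the observation, so the player has the same information
as before. The value $V^*$ of the resulting instance satisfies
$|4V^*-2T-V^\circ|\le T\kappa=\delta\eta\beta^3$.

By~\eqref{eq:final}, an estimate of $V^*$ within $\eps:=\delta\eta\beta^3/4$
yields $Z^*$ within $5\delta$. All of $T$, $K$, $B$, $1/\gamma$, $1/\beta$ and
$1/\eta$ are polynomial in $N+M$, and the weights $p_{i,\sigma}(j)$ are
multiples of $\beta^2/2$. So $\eps$ and every probability and reward in the
instance have polynomially bounded numerators and denominators. The theorem
follows from Theorem~\ref{thm:cfls}.\qed

\section{Stochastic knapsack: Proof of Theorem~\ref{thm:knapsack}}
\label{sec:knapsack}

\paragraph{Reduction}
Take the construction of Section~\ref{sec:pspace} with the opposite tilt,
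$\nu_i:=\nu_0-\xi d_i$. The capacity is $T$, and each arm becomes an item of
value $1$. Item $i$ has size $m$ with probability $q\,w_m(\nu_i)$, for
$1\le m\le T$. With the remaining probability it has size $T+1$.

\paragraph{Analysis}
There are at least $T$ items and stopping early never helps. So knapsack
policies correspond to renewal policies, with the size of an item playing the
role of the number of pulls up to and including the first failure. An item fits
exactly when the corresponding run ends with a failure within the horizon. By
Claim~\ref{cl:compensation} with $\zeta=-\xi$, the optimal expected value is
\[
G(T)-q\xi\min_\alpha\chi(\alpha)\;.
\]
By Claim~\ref{cl:charge}, this is at least $G(T)-q\xi\lambda/2$ if and only if
$\Phi$ is true.

Membership in $\PSPACE$ follows by depth-first evaluation as in
Section~\ref{sec:model}. The depth of the recursion is at most the number of
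items.\qed

\section{Conclusion}
\label{sec:conclusion}

Our reductions use priors with many atoms, tuned separately for each arm. They
do not cover Beta priors, or instances in which all arms have the same prior.
It would be interesting to know the complexity of those cases.

For Bernoulli rewards our gap is exponentially small, and we do not know if
Theorem~\ref{thm:bounded} extends to them. For general rewards we exclude a
fully polynomial approximation scheme. This leaves open whether $V^*$ can be
approximated in polynomial time within every fixed factor $1-\eps$, and whether
the optimal Bayesian regret can be approximated within a constant factor.

\end{document}
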